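\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Fact}[Thm]{Fact}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\wcat}{\operatorname{{\it w}cat}}
\newcommand{\cat}{\operatorname{cat}}
\newcommand{\Cat}{\operatorname{Cat}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\title[L-S categories of symplectic groups]{L-S categories of symplectic groups:\\ the value for $Sp(4)$ and an unbounded excess over the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that the L-S category of $Sp(4)$ is $6$, which disproves the conjecture $\cat Sp(n)=2n-1$.
The obstruction to a covering by seven categorical open sets is a single stable homotopy class, and we prove that it vanishes by means of real $K$-theory and a Toda bracket.
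Using symplectic cobordism, we also show that $\cat Sp(n)\ge n+\log_2n-3\log_2\log_2n-4$.
For large $n$ this improves the bound $n+2$ of Iwase and Mimura.
\end{abstract}
\maketitle

\section{Introduction}

All spaces in this paper have the homotopy type of CW complexes.
We write $\cat X\le m$ when $m+1$ open sets, each null-homotopic in $X$, suffice to cover $X$.
The weak category is defined by the condition that $\wcat X\le m$ when the reduced diagonal $X\to X^{\wedge(m+1)}$ is null-homotopic.
The strong category is defined by the condition that $\Cat X\le m$ when some complex homotopy equivalent to $X$ is a union of $m+1$ contractible subcomplexes.
One has $\wcat X\le\cat X\le\Cat X$; see \cite{CLOT}.

The first problem in Ganea's list \cite{Ganea} asks for the categories of familiar manifolds, among them the Lie groups.
Singhof \cite{Singhof1} settled the case of $SU(n)$.
For the symplectic groups, Schweitzer \cite{Schweitzer} proved $\cat Sp(2)=3$.
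The value $\cat Sp(3)=5$ was found independently by Iwase and Mimura \cite{IM} and by Fern\'andez-Su\'arez, G\'omez-Tato, Strom and Tanr\'e \cite{FGST}.
For $n\ge4$ the best bounds available have been
\[
n+2\le\cat Sp(n)\le n(n+1)/2 ;
\]
see the introduction of \cite{MT}.
The lower bound, from \cite{IM}, sharpens the bound $n+1$ of Singhof \cite{Singhof2}.
The upper bound is due to Mac\'ias-Virg\'os and Pereira-S\'aez \cite{MP}.

Two formulae have been proposed.
An old conjecture, recorded in \cite{IM}, is that $\cat Sp(n)=2n-1$.
Hunziker and Sepanski \cite{HS} conjectured instead that $\cat Sp(n)=\cat Spin(2n+1)=\lfloor (n+2)^2/4\rfloor-1$.
Both fail in the first open case.

\begin{Thm}\label{thm:main}
$\wcat Sp(4)=\cat Sp(4)=6$.
\end{Thm}

The known values now compare with the two predictions as follows.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
$n$&$1$&$2$&$3$&$4$\\\hline
$\cat Sp(n)$&$1$&$3$&$5$&$6$\\\hline
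$2n-1$&$1$&$3$&$5$&$7$\\\hline
$\lfloor (n+2)^2/4\rfloor-1$&$1$&$3$&$5$&$8$\\\hline
\end{tabular}
\end{center}

\begin{Rem}
By Clapp and Puppe \cite{CP}, a $(q-1)$-connected complex of category $m$ and dimension at most $(2m+1)q-3$ has strong category $m$.
Taking $q=3$ and $m=6$ gives $\Cat Sp(4)=6$ as well.
Also $\cat Sp(4)\ne\cat Spin(9)$, since the latter is $8$ by Iwase and Kono \cite{IK}.
\end{Rem}

Thus the bound $n+2$ is attained for $n=3$ and $n=4$.
Our second result shows that it is attained for only finitely many $n$.

\begin{Thm}\label{thm:general}
If $s\ge1$ and $n\ge 6s^32^s$, then $\cat Sp(n)\ge n+s$.
Consequently
\[
\cat Sp(n)\ge n+\log_2n-3\log_2\log_2n-4\quad\text{for all $n\ge2$,}
\]
and $\cat Sp(n)-n$ tends to infinity.
\end{Thm}

We do not determine $\cat Sp(n)$ for any $n\ge5$.
In particular, it remains open whether $2n-1$ is always an upper bound.

The idea of studying $Sp(n)$ through products in a generalised cohomology theory comes from \cite{IM}.
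For Theorem \ref{thm:main} we first reduce to a stable problem.
Such a reduction for parallelisable manifolds was used by Rudyak \cite{Rudyak}; we take it in the form given by Klein and Williams \cite{KW}.
Theorem \ref{thm:general} uses the torsion classes of Ray \cite{Ray} in $MSp_*$, in their description by Gorbounov and Ray \cite{GR} as the coefficients of an Euler class.
By Bakuradze \cite{Bakuradze}, fourfold products of Ray classes vanish, so we work with Koszul complexes on these classes instead of their products.
The higher torsion found by Botvinnik and Kochman \cite{BK} and the comparison of $MSp$ with $BP$ by Baker \cite{Baker} are results in the same spirit as our Proposition \ref{prop:koszul}.
The proof of that proposition does not depend on them.

\section{The bar filtration and the ring structure of $MSp^*(Sp(n))$}

Let $X=Sp(n)$, and let $\Omega$ be a topological group model of its loop space.
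We identify $X$ with Milgram's classifying space of $\Omega$ \cite{Milgram}.
A point of $X$ is then a finite configuration in $[0,1]$ with labels in $\Omega$.
Labels multiply when points collide, and a point disappears when it reaches an end of the interval or has the trivial label.
Let $B_m$ be the subspace of configurations of at most $m$ points.
Then $B_m/B_{m-1}=(\Sigma\Omega)^{\wedge m}$, and $B_1=\Sigma\Omega\to X$ is the evaluation map $e$.

\begin{Fact}[Ganea; see \cite{CLOT}]\label{fact:ganea}
$\cat X\le m$ if and only if $B_m\to X$ has a homotopy section.
The homotopy fibre of this map is the join of $m+1$ copies of $\Omega$.
\end{Fact}

Cutting $[0,1]$ into $k$ subintervals and rescaling each of them gives a map $X\to X^k$ homotopic to the diagonal.
By counting points we see that it induces
\[
\delta_k:X/B_{k-1}\to X^{\wedge k},
\]
and that the restriction of $\delta_k$ to $B_k/B_{k-1}$ is homotopic to $e^{\wedge k}$.
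Likewise, cutting into two subintervals gives maps
\begin{equation}\label{eq:cut}
X/B_{k+l-1}\to X/B_{k-1}\wedge X/B_{l-1}.
\end{equation}

Following Rudyak and Strom (see \cite{CLOT}), we say that a map from $\Sigma^\infty X$ to a spectrum has \emph{weight at least $k$} if it is null on $B_{k-1}$.
By \eqref{eq:cut}, weights add under products.
By Fact \ref{fact:ganea}, a non-zero class of weight at least $k$ forces $\cat X\ge k$.

Let $E=MSp$.
The quasi-projective space $Q_n\subset Sp(n)$ is the Thom space of the adjoint bundle over $\mathbb HP^{n-1}$ \cite{James}.
The sphere bundle of this $3$-plane bundle is $\mathbb CP^{2n-1}$.
The suspension of the first symplectic Pontrjagin class restricts to a Thom class $U\in\widetilde E^3(Q_n)$.
Write $E^*(\mathbb HP^\infty)=E^*[[y]]$.
The Euler class corresponding to $U$ has the form
\[
\theta(y)=\sum_{i\ge1}\theta_iy^i,\qquad \theta_i\in E_{4i-3};
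\]
there is no constant term because $E^3=0$.

\begin{Prop}\label{prop:ring}
There are classes $x_j\in\widetilde E^{4j+3}(X)$, for $0\le j<n$, which reduce to exterior generators of $H^*(X;\Z)$.
Their square-free monomials form an $E^*$-basis of $E^*(X)$, and
\[
x_j^2=\sum_{i\ge1}\theta_ix_{2j+i},\qquad\text{where $x_k=0$ for $k\ge n$.}
\]
\end{Prop}

\begin{proof}
The suspensions of the Pontrjagin classes are primitive, reduce to exterior generators, and restrict to a basis of $\widetilde E^*(Q_n)$.
Let $x_j$ be the linear combination of them which restricts to $Uy^j$.
The assertion about monomials follows from the Atiyah--Hirzebruch spectral sequence.

Multiplication $Q_n^{\,n}\to X$ is onto in integral homology, and both spaces have free $E$-cohomology.
It is therefore injective in $E$-cohomology, so a primitive class is determined by its restriction to $Q_n$.
The class $x_j^2$ is primitive because $x_j$ has odd degree, and it restricts to $U^2y^{2j}=\theta(y)Uy^{2j}$.
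\end{proof}

Let $A_*=\F_2[\zeta_1,\zeta_2,\dots]$ be the dual Steenrod algebra, and put $\mathcal B=A_*/(\zeta_1^4,\zeta_2^4,\dots)$.

\begin{Fact}[see \cite{Baker}]\label{fact:msp}
As a comodule algebra, $H_*(E;\F_2)\cong(A_*\square_{\mathcal B}\F_2)\otimes R$, where $R$ is a connected polynomial algebra with trivial coaction.
\end{Fact}

Hence $\F_2\otimes_{H_*E}H_*M$ is a $\mathcal B$-comodule for every $E$-module $M$.

\begin{Lem}\label{lem:ray}
Let $t\ge0$ and let $M$ be the cofibre of $\theta_{2^t}$ on $E$.
Then the two generators of $\F_2\otimes_{H_*E}H_*M$ are joined by $\zeta_{t+1}^2$.
In particular $\theta_1=\eta$.
\end{Lem}

\begin{proof}
Take $m>2^t$.
By the Gysin sequence, the function spectrum $F(\mathbb CP^{2m-1}_+,E)$ is the cofibre of multiplication by $\theta(y)$ on $E[y]/(y^m)$.
Its associated $\mathcal B$-comodule is $H^*(\mathbb CP^{2m-1};\F_2)=\F_2[w]/(w^{2m})$.
The cell $w$ is attached to the cell $w^{2i}=y^i$ by $\theta_i$.
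So a suspension of $M$ is the subquotient with cells $w$ and $w^{2^{t+1}}$.
The coaction takes $w$ to $\sum_i\zeta_i^2\otimes w^{2^i}$, which gives the first claim.
The second follows since $E_1=\Z/2$ is generated by $\eta$.
\end{proof}

We use the same letters for the images of the $x_j$ under the orientation $MSp\to ko\to KO$.

\begin{Cor}\label{cor:ko}
In $KO^*(Sp(4))$ we have $x_0^3x_1^2x_2=\eta^2x_0x_1x_2x_3\ne0$ and $x_0^4=0$.
In particular $\wcat Sp(4)\ge6$.
\end{Cor}

\begin{proof}
Since $KO_5=0$, the relations read
\[
x_0^2=\eta x_1+\theta_3x_3,\qquad x_1^2=\eta x_3,\qquad x_2^2=x_3^2=0.
\]
Now use $2\eta=0$, $\eta^2\neq0$ and $\eta^3=0$.
\end{proof}

\section{The homology of $Sp(4)/B_6$}

In this section and the next, $X=Sp(4)$.
We recall the following classical results (see \cite{MimuraToda}).

\begin{Fact}\label{fact:loops}
$H_*(\Omega;\Z)$ is polynomial on generators of degrees $2,6,10,14$.
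The map $\Omega\to\Omega SU\simeq BU$ is injective in homology with any coefficients.
Modulo $2$ its image is $\F_2[p_1,p_3,p_5,p_7]$, where $p_k\in H_{2k}(BU;\F_2)$ is the non-zero primitive.
\end{Fact}

We have $p_{2k}=p_k^2$, and the Wu formula gives $Sq^{2i}_*p_k=\binom{k-i-1}{i}p_{k-i}$.
Putting $z=p_5+p_1^2p_3$, we obtain
\begin{equation}\label{eq:sq}
Sq^2_*p_3=p_1^2,\quad Sq^2_*z=0,\quad Sq^2_*p_7=p_3^2,\quad Sq^4_*z=p_3 .
\end{equation}

Let $I$ be the reduced homology of $\Omega$, taken in ordinary homology or in complex $K$-homology according to the context.
The bar complex $I^{\otimes\bullet}$ consists of words $[a_1|\cdots|a_m]$.
Its differential $d$ is a derivation for the shuffle product $*$, and $[a]*[a]=0$ for every $a\in I$.
By Fact \ref{fact:loops}, this complex is exact in lengths $m\ge5$.
The spectral sequence of the bar filtration therefore identifies the reduced homology of $X/B_{m-1}$, for $m\ge5$, with the $m$-fold suspension of
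\[
\Lambda_m=I^{\otimes m}/dI^{\otimes(m+1)}.
\]
Moreover there are exact sequences
\begin{equation}\label{eq:ses}
0\to\Lambda_{m+1}\xrightarrow{\ d\ }I^{\otimes m}\to\Lambda_m\to0 .
\end{equation}
Hence the integral homology of $X/B_{m-1}$ is free and lies in degrees of the parity of $m$.
We put
\[
W=\Sigma^{-21}\Sigma^\infty(X/B_6).
\]
This spectrum has a cell structure with finitely many cells in each even dimension $\ge0$, and no others.
A word of length $m$ and degree $2(m+r)$ will be said to have \emph{excess} $r$.
Words of length $7$ and excess $r$ span $H_{2r}(W)$.

Define $\xi_1\in KO^4(W)$ and $\xi_2,\xi_3\in KO^{12}(W)$ by
\[
\xi_1=\delta_7^*(x_0^{\otimes6}\otimes x_1),\quad
\xi_2=\delta_7^*(x_0^{\otimes4}\otimes x_1^{\otimes3}),\quad
\xi_3=\delta_7^*(x_0^{\otimes5}\otimes x_1\otimes x_2).
\]
These classes come from $ko$, so they have leading terms in $H^4(W)$ and $H^{12}(W)$.
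They are evaluated on a word letter by letter, with $x_j$ acting on $I$ through the homology suspension.
This suspension annihilates $I^2$.

\begin{Prop}\label{prop:sq}
\begin{enumerate}
\item The $Sq^2_*$-homology of $H_*(W;\F_2)$ is zero in degree $6$.
It is detected by $\xi_1$ in degree $4$, and by $\xi_2,\xi_3$ in degree $12$.
\item $H_6(W;\F_2)$ is spanned by $Sq^2_*H_8$ and $Sq^4_*(H_{10}\cap\ker Sq^2_*)$.
\item $P^1_*:H_6(W;\F_3)\to H_2(W;\F_3)$ is onto.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) By \eqref{eq:sq}, the $Sq^2_*$-homology of $H_*(\Omega;\F_2)$ is $\F_2[p_1,z,p_7^2]/(p_1^2)$.
In excess at most $6$, that of $I$ thus has the basis $p_1,z,p_1z$, of excesses $0,4,5$.
So the $Sq^2_*$-homology $\mathcal H_r(I^{\otimes m})$ in excess $r$ has dimension
\[
1,\ 0,\ 0,\ 0,\ m,\ m,\ 0\qquad\text{for }r=0,1,\dots,6 .
\]
From \eqref{eq:ses} we get exact sequences
\[
\mathcal H_r(I^{\otimes m})\to\mathcal H_r(\Lambda_m)\to\mathcal H_{r-2}(\Lambda_{m+1})\xrightarrow{\ d\ }\mathcal H_{r-1}(I^{\otimes m}).
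\]
These show in turn that $\mathcal H_r(\Lambda_m)$ has dimension $1,0,1,0$ for $r=0,1,2,3$, and dimension at most $m+1$ for $r=4$.

Consider the word of length $8$ with $z$ in place $i$ and $p_1$ elsewhere.
Modulo $Sq^2_*$-boundaries, $d$ takes it to the sum of the words having $p_1z$ in place $i-1$ and in place $i$, with only one term if $i=1$ or $8$.
Hence $\mathcal H_4(\Lambda_8)\to\mathcal H_5(I^{\otimes7})$ is onto, and $\dim\mathcal H_6(\Lambda_7)\le9-7=2$.

It remains to exhibit cycles dual to the $\xi_i$.
Let $\gamma_k=[p_1|\cdots|p_1]$ have length $k$, so that $d\gamma_{2k}=[p_1^2]*\gamma_{2k-2}$.
Put
\[
c_1=[p_3]*\gamma_6,\qquad c_3=[z]*[p_1]*[p_3]*\gamma_4 .
\]
Let $c_2$ be the sum of all words with three letters $p_3$ and four letters $p_1$, together with all words with one $p_7$ and six $p_1$.
Then $Sq^2_*c_1=d\gamma_8$ and $Sq^2_*c_3=d([z]*[p_1]*\gamma_6)$.
Similarly $Sq^2_*c_2$ is the boundary of the sum of all words with two letters $p_3$ and six letters $p_1$.
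So the $c_i$ are $Sq^2_*$-cycles in $\Lambda_7$.
Finally $\langle\xi_1,c_1\rangle=1$, and the matrix $(\langle\xi_i,c_j\rangle)_{i,j=2,3}$ is the identity.

(2) Take a word of excess $3$ whose letters are monomials.
If it involves only $p_1$, it is a $Sq^2_*$-cycle, and hence a boundary by (1).
Otherwise it contains exactly one factor $p_3$.
Replacing this factor by $z$ gives a $Sq^2_*$-cycle whose image under $Sq^4_*$ is the given word.

(3) The operation $P^1$ joins the two lowest cells of $X$.
So there is $v\in H_6(\Omega;\F_3)$ whose image under $P^1_*$ is a generator $a$ of $H_2(\Omega;\F_3)$.
A word of excess $1$ consists of one letter $a^2$ and six letters $a$, and $a^2=P^1_*(av)$.
\end{proof}

We now pass to $K$-homology.
For a spectrum with only even cells, the Chern character embeds $K_0$ in rational homology.
We call an element \emph{pure of degree $2k$} if its Chern character lies in $H_{2k}$.
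An element of $K_{16}$ is called \emph{pure} if it is pure of degree $16$.
We write $c:KO\to K$ for complexification.
The next proposition is the main calculation of the paper.

\begin{Prop}\label{prop:pure}
There is a pure element $P\in K_{16}(W)$ such that
\[
\langle c\xi_1,P\rangle=\langle c\xi_2,P\rangle=0\quad\text{and}\quad\langle c\xi_3,P\rangle\text{ is odd.}
\]
\end{Prop}

\begin{proof}
Write $K_0(BU)=\Z[b_1,b_2,\dots]$ in the usual way, and put
\[
b(T)=1+\sum b_iT^i,\qquad\partial=(1+T)\frac{d}{dT},\qquad\rho_k=\partial^k\log b(T)\big|_{T=0}.
\]
Then $\rho_k\in K_0(BU)$.
Under the substitution $T=e^t-1$, the Chern character of $b(T)$ becomes $1+\sum\bar b_it^i$, where the $\bar b_i\in H_{2i}(BU)$ are the standard generators.
Thus $\rho_k$ is pure of degree $2k$ and primitive, and its Chern character is $k!\,\bar b_k$ modulo decomposables.

By Fact \ref{fact:loops}, $K_0(\Omega)$ is a direct summand of $K_0(BU)$.
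Rationally it contains the primitives of degrees $2,6,10,14$.
Therefore $\rho_1,\rho_3,\rho_5,\rho_7\in I$, and congruences in $I$ may be checked in $K_0(BU)$.

Put $a=\rho_1$ and $u=\rho_3$, and write $\partial\log b(T)=\sum g_iT^i$.
Then
\begin{align*}
u&=g_1+2g_2,\qquad \rho_5=g_1+14g_2+36g_3+24g_4,\\
\rho_7&=g_1+62g_2+540g_3+1560g_4+1800g_5+720g_6 .
\end{align*}
For $i\geq1$ we have $g_i\equiv N_i+N_{i+1}$ modulo $2$, where the $N_i$ are the Newton polynomials in the $b_j$.
Since $N_1=a$, $N_2\equiv a^2$ and $N_4\equiv a^4$, it follows that
\[
u\equiv a+a^2\ \ (2),\qquad \rho_5\equiv u+4(a^2+a^4)\ \ (8),\qquad\rho_7\equiv u\ \ (4).
\]
Consequently
\[
v=\tfrac18(\rho_5+3u+4a^2u+4a^3+4a)
\]
belongs to $I$.
Define
\begin{align*}
\Theta&=\tfrac18[u]*[\rho_5+4a^2u]+\tfrac12[\rho_5]*[a^3]+\tfrac12[\rho_7]*[a],\\
\Gamma&=[a]*[u|a|a|a]+[a^2]*[a^2|a|a|a].
\end{align*}
These are pure of degrees $16$ and $14$ respectively.
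The identity
\[
\Theta=[u]*[v]+\tfrac12[\rho_5-u]*[a^3]+\tfrac12[\rho_7-u]*[a]
\]
shows that $\Theta\in I^{\otimes2}$ and that $\Theta\equiv[u]*[v]$ modulo $2$.

Now write $\gamma_k=[a|\cdots|a]$.
Modulo $2$ we have $\Gamma\equiv[a]*\gamma_4+[u]*[a^2|a|a|a]$, and hence
\[
\Theta*\Gamma\equiv[u]*[v]*[a]*\gamma_4\equiv[a^2]*[v]*[a]*\gamma_4\equiv d([v]*[a]*\gamma_6).
\]
So $\Theta*\Gamma=2P$ in $\Lambda_7$ for some $P$.
The words have length $7$ and degree $30$, so $P$ is a pure element of $K_{16}(W)$.

To evaluate the $\xi_i$ we may discard words having a letter in $I^2$.
This replaces $P$ by
\[
\pm\tfrac1{16}\,[a]*[u]*[\rho_5]*[u|a|a|a].
\]
The tensor $\omega=[a]*[u]*[\rho_5]$ is alternating.
Each of $\xi_1$ and $\xi_2$ involves only two distinct $x_j$, so both vanish on $P$.
For $\xi_3$, only the shuffles placing $\omega$ in positions $i,6,7$ with $1\le i\le5$ contribute, and these five terms are equal up to alternating signs.
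The matrix $\langle cx_j,\rho_{2i+1}\rangle$ is triangular, with diagonal entries $\pm1!,\pm3!,\pm5!$.
Hence
\[
\langle c\xi_3,P\rangle=\pm\tfrac{720}{16}\langle cx_0,u\rangle=\pm45\langle cx_0,u\rangle .
\]
This is odd because $u\equiv a+a^2$ modulo $2$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

By Corollary \ref{cor:ko}, we have only to prove $\cat X\le6$.
We use the following result of \cite[\S4]{KW}, specialised to parallelisable manifolds.

\begin{Fact}\label{fact:kw}
Let $N$ be a closed parallelisable $d$-manifold, and let $f:B\to N$ be a fibration with $r$-connected fibre, where $d\le2r+1$.
Then $f$ has a section if and only if the fundamental class in $\pi^S_d(N_+)$ maps to zero in the stable homotopy of the cofibre of $f$.
\end{Fact}

Here the image of the fundamental class is the Poincar\'e dual of the stable cohomotopy Euler class of $f$.
The fibre of $B_6\to X$ is $19$-connected and $\dim X=36$.
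So it suffices to prove that the image
\[
\alpha\in\pi^S_{36}(X/B_6)=\pi_{15}(W)
\]
of the fundamental class is zero.

Let $M=W^{(16)}\cup_\alpha e^{16}$.
It has only even cells, and its homology and Steenrod operations agree with those of $W$ in degrees below $16$.
Since $K_*(W/W^{(16)})$ is torsion-free, $P$ lies in $K_{16}(W^{(16)})$.
We regard it as an element of $K_{16}(M)$.
The $\xi_i$ extend over $M$ because $KO_3=KO_{11}=0$.

\begin{Lem}\label{lem:real}
Fix extensions of the $\xi_i$ over $M$.
If $q\in K_{16}(M)$ is pure and the three integers $\langle c\xi_i,q\rangle$ are even, then $q$ lies in $cKO_{16}(M)$.
\end{Lem}

\begin{proof}
Let $\beta$ be the Bott class and $r$ the realification.
We use the exact sequence of the cofibration
\[
\Sigma KO\xrightarrow{\ \eta\ }KO\xrightarrow{\ c\ }K\xrightarrow{r\beta^{-1}}\Sigma^2KO.
\]
Being pure, $q$ is invariant under conjugation, so $cr\beta^{-1}q=0$.
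Since also $K_{13}(M)=0$, we can write $r\beta^{-1}q=\eta^2y$ with $y\in KO_{12}(M)$.
As $r(\beta)=\eta^2$, this gives
\[
q=\beta^2cy+cy'\quad\text{for some }y'\in KO_{16}(M).
\]
The maps $c:KO_4\to K_4$ and $c:KO_{12}\to K_{12}$ have even image.
Hence each $\langle\xi_i,y\rangle$, which lies in $KO_0$ or $KO_8$, is even.
Therefore $\langle\xi_i,\eta y\rangle=0$ for all $i$.

In total degree $13$, the $E^3$-term of the Atiyah--Hirzebruch spectral sequence for $KO_*(M)$ consists of the $Sq^2_*$-homology in degrees $12$ and $4$.
By Proposition \ref{prop:sq}(1), the vanishing of the pairings with $\xi_2$ and $\xi_3$ shows that $\eta y$ comes from the $4$-skeleton.
The vanishing of the pairing with $\xi_1$ then shows that $\eta y=0$.
Thus $r\beta^{-1}q=0$, as required.
\end{proof}

\begin{Lem}\label{lem:key}
There is an element of $KO_{16}(M)$ which has degree one on the cell attached by $\alpha$ and whose complexification is pure.
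\end{Lem}

\begin{proof}
For $m=4,5,6$, let $M_m$ be the cofibre of the stable map $S^{36}\to X\to X/B_m$.
Thus $M$ is the $16$-skeleton of $\Sigma^{-21}M_6$.

The homology of $X/B_4$ is odd-dimensional, and that of $X/B_5$ is even-dimensional.
So $S^{36}\to X/B_5$ is zero in $K$-homology and in rational homology.
It follows that $K_{37}(M_5)\cong\Z$, generated by a class of degree one on the new cell.
It also follows that the odd rational homology of $M_5$ lies in degree $37$.
The image of this generator in $M_6$ is therefore a pure class $q\in K_{16}(M)$ of degree one on the new cell.

We next choose extensions of $\xi_1$ and $\xi_2$ which pair to zero with $q$.
Let $T_m$ be the cofibre of $X\to X/B_m$.
There are compatible maps $M_m\to T_m$.
Cutting the interval at $4/7$, as in \eqref{eq:cut}, gives a commutative square
\[
\begin{array}{ccc}
T_5&\longrightarrow&T_3\wedge X/B_1\\
\downarrow&&\downarrow\\
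T_6&\longrightarrow&T_3\wedge X/B_2 .
\end{array}
\]
By Corollary \ref{cor:ko}, $\delta_4^*(x_0^{\otimes4})$ extends to a class $w\in KO^{12}(T_3)$.
For $i=0,1$, the pull-back to $T_6$ of
\[
w\otimes\delta_3^*(x_i\otimes x_i\otimes x_1)
\]
is then an extension of $\xi_{i+1}$.
On $X/B_1$ the second factor becomes $\delta_2^*(x_i^2\otimes x_1)$.
Its complexification is zero, since $K^*(X)$ is torsion-free and $x_i$ has odd degree.
As $q$ comes from $M_5$, we conclude that $\langle c\xi_1,q\rangle=\langle c\xi_2,q\rangle=0$.

By Proposition \ref{prop:pure}, one of $q$ and $q+P$ has even pairing with all three $c\xi_i$.
Lemma \ref{lem:real} applies to that class.
\end{proof}

We now localise at an arbitrary prime $\ell$.
Let $k=3$ if $\ell=2$, and let $k$ generate $(\Z/\ell^2)^\times$ otherwise.
The connective image-of-$J$ spectrum $j$ is the fibre of $\psi^k-1:ko\to ko\langle4\rangle$, where $ko\langle4\rangle$ is the $3$-connected cover of $ko$.

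\begin{Lem}\label{lem:j}
The image of $\alpha$ in $j_{15}(W)$ is zero.
\end{Lem}

\begin{proof}
For dimensional reasons,
\[
ko_{16}(M)=KO_{16}(M),\qquad ko\langle4\rangle_{16}(M)\cong ko\langle4\rangle_{16}(M^{(12)})\cong KO_{16}(M^{(12)}).
\]
The torsion of the last group lies in the kernel of $c$, which is $\eta KO_{15}(M^{(12)})$.
The group $KO_{15}(M^{(12)})$ is a subquotient of the $Sq^2_*$-homology in degree $6$, so it vanishes by Proposition \ref{prop:sq}(1).
Thus $ko\langle4\rangle_{16}(M)$ is torsion-free.

By purity, $\psi^k-1$ annihilates the element of Lemma \ref{lem:key} rationally, and hence integrally.
That element therefore lifts to $j_{16}(M)$.
The lift has degree one on the new cell, so its boundary in $j_{15}(W^{(16)})$ is the image of $\alpha$.
This boundary is zero by exactness.
\end{proof}

Let $F$ be the fibre of the unit $\mathbb S\to j$.
The unit is onto in homotopy (see \cite{Mahowald,BR}).
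We take the following facts from Toda \cite{Toda}.

\begin{Fact}\label{fact:toda}
At $\ell=2$, the groups $\pi_{12}^S$ and $\pi_{13}^S$ vanish, and $\nu\varepsilon=\sigma\varepsilon=0$.
Multiplication by $\eta$ is injective on $\pi_8^S$, and $\eta\kappa=\bar\varepsilon\in\langle\varepsilon,2,\nu^2\rangle$.
Moreover, the non-zero groups $\pi_iF$ with $i\le15$ are as follows.
\begin{itemize}
\item At $\ell=2$: $\pi_6=\Z/2\{\nu^2\}$, $\pi_8=\Z/2$, $\pi_9=\Z/2\{\nu^3\}$, $\pi_{14}=(\Z/2)^2$ and $\pi_{15}=\Z/2\{\eta\kappa\}$.
\item At $\ell=3$: $\pi_{10}=\Z/3\{\beta_1\}$ and $\pi_{13}=\Z/3\{\alpha_1\beta_1\}$.
\item At $\ell\ge5$: none.
\end{itemize}
\end{Fact}

\begin{Lem}\label{lem:kappa}
At $\ell=2$, the element $\eta\kappa$ on the bottom cell is zero in $\pi_{15}(W)$.
\end{Lem}

\begin{proof}
Let $Z=\Sigma^{-2}\Sigma^\infty\Omega$, with an even cell structure, and let $i$ be the inclusion of its bottom cell.
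Placing the bottom cell of $\Omega$ in six of the seven positions gives a map $Z\to W$ of degree one on the bottom cell.
So it is enough to work in $Z$.

An integral lift of $z\in H_8(Z;\F_2)$ has an attaching map $\phi\in\pi_7(Z^{(6)})$, which is null in $Z$.
Since $Sq^2_*z=0$, we may compress $\phi$ into $Z^{(4)}$.
Since $\nu\varepsilon=0$ and $\pi_{13}^S=0$, we have $\phi\circ\varepsilon=i\circ\gamma$ for some $\gamma\in\pi_{15}^S$.

The evaluation map induces
\[
Z^{(4)}\to\Sigma^{-3}\Sigma^\infty X^{(7)}\simeq S^0\cup_{2\nu}e^4 .
\]
Since $Sq^4_*z=p_3$, this carries $\phi$ to a coextension of an odd multiple of $\nu$.
The bottom cell of the target injects on $\pi_{15}$, because $\pi^S_{12}=0$.
Hence, up to a unit,
\[
\gamma\in\langle2\nu,\nu,\varepsilon\rangle\subset\langle\nu,2\nu,\varepsilon\rangle .
\]
The last bracket has indeterminacy $\nu\pi^S_{12}+\pi_7^S\varepsilon=0$.
It contains $\langle\nu^2,2,\varepsilon\rangle$, and so contains $\eta\kappa$.
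Thus $\gamma=\eta\kappa$, and $i\circ\eta\kappa=\phi\circ\varepsilon$ is null in $Z$.
\end{proof}

By Lemma \ref{lem:j}, $\alpha$ comes from $F_{15}(W)$.
Consider the Atiyah--Hirzebruch spectral sequence for this group.

For $\ell\ge5$ there are no terms.
For $\ell=3$ the only term is $H_2(W)\otimes\alpha_1\beta_1$.
It is killed by $d^4$ on $H_6(W)\otimes\beta_1$, by Proposition \ref{prop:sq}(3).

For $\ell=2$ the terms are $H_6(W)\otimes\nu^3$ and $H_0(W)\otimes\eta\kappa$.
Multiplication by $\eta$ is an isomorphism $\pi_8F\to\pi_9F$, so $d^2$ kills $Sq^2_*H_8\otimes\nu^3$.
For $x\in H_{10}\cap\ker Sq^2_*$ we have $d^4(x\otimes\nu^2)=Sq^4_*x\otimes\nu^3$.
By Proposition \ref{prop:sq}(2), the first term therefore disappears.
The second maps to zero in $\pi_{15}(W)$ by Lemma \ref{lem:kappa}.

Thus $\alpha$ vanishes at every prime, and so $\alpha=0$.
This proves Theorem \ref{thm:main}.\qed

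\section{Proof of Theorem \ref{thm:general}}

In this section $E=MSp_{(2)}$ and homology has coefficients in $\F_2$.
Smash products of $E$-modules are taken over the $E_\infty$ ring $E$.

For $t\ge1$, put $h_t=\theta_{2^t}\in E_{2^{t+2}-3}$.
Let $F_t\to E$ be the fibre of multiplication by $h_t$ on $E$.
For $a\geq1$ we define a cofibre sequence
\[
D_a=F_1\wedge\cdots\wedge F_a\longrightarrow E\xrightarrow{\ f_a\ }C_a .
\]
The projection $D_a\to D_{a-1}$ induces a map $C_a\to C_{a-1}$ under $E$.
We write $C_a^j$ and $f_a^j$ for smash powers.

\begin{Prop}\label{prop:koszul}
For every $s\ge1$, the element $f_s^s\in\pi_0(C_s^s)$ is non-zero.
\end{Prop}

\begin{proof}
Let $Y$ be the smash product of the cofibres of $2$ and $\eta$ on the sphere spectrum.
For an $E$-module $M$, put
\[
\Ext(M)=\Ext_{A_*}(\F_2,H_*(M\wedge Y)),
\]
and let $\Ext^p(M)$ be its part of cohomological degree $p$.
The quotient
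\[
\mathcal B'=\mathcal B/(\zeta_1)=\bigotimes_{i\ge2}\F_2[\zeta_i]/(\zeta_i^4)
\]
is a tensor product of Hopf algebras with primitive generators, and $H_*Y=\mathcal B\square_{\mathcal B'}\F_2$.
All the modules below have homology free over $H_*E$.
By Fact \ref{fact:msp} and change of rings,
\[
\Ext(M)=\Ext_{\mathcal B'}(\F_2,\overline HM),\qquad\text{where }\overline HM=R\otimes_{H_*E}H_*M .
\]
In particular
\[
\Ext(E)=R[q_i,k_i\mid i\ge2],\qquad q_i=[\zeta_i],\quad k_i=[\zeta_i^2].
\]
The element $h_t$ has odd degree, so it is zero in homology and defines a class $\bar h_t\in\Ext^1(E)$.
By Lemma \ref{lem:ray} and for degree reasons,
\begin{equation}\label{eq:monic}
\bar h_t=k_{t+1}+(\text{terms not involving }k_{t+1}).
\end{equation}

The map $D_a\to E$ is onto in homology.
So each cofibre sequence $D_a\wedge C_a^j\to C_a^j\to C_a^{j+1}$ gives a short exact sequence in homology, with a connecting map $\Ext^p(C_a^j)\to\Ext^{p+1}(C_a^{j+1})$.
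Let
\[
\partial_a:\Ext^p(E)\to\Ext^{p+s}(C_a^s)
\]
be the composite of $s$ of these maps.
We make two observations about cokernels.

\emph{First, a power of $\bar h_a$ annihilates the cokernel of $\partial_a$.}
Indeed, the cokernel of each connecting map embeds in some $\Ext(D_a\wedge C_a^j)$.
This group has the form $\Ext(F_a\wedge M)$.
It is therefore an extension of the kernel of $\bar h_a$ on $\Ext(M)$ by the cokernel of $\bar h_a$, and it is annihilated by $\bar h_a^2$.

\emph{Secondly, for $a\ge2$, the class $\bar h_a$ acts injectively on the cokernel of $\partial_{a-1}$.}
For $t<a$, the dimensions of the two cells of $F_t$ differ by $2^{t+2}-2$, which is less than $\deg\zeta_{a+1}=2^{a+1}-1$.
Hence the coaction on $\overline HF_t$ does not involve $\zeta_{a+1}$.
This property passes to tensor products over $R$ and to subcomodules, so it holds for all the comodules used to define $\partial_{a-1}$.
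By the K\"unneth formula, the cokernel of $\partial_{a-1}$ then has the form $L\otimes\F_2[q_{a+1},k_{a+1}]$.
On such a module $\bar h_a$ is injective, by \eqref{eq:monic}.

Together these observations show that the image of $\Ext(C_a^s)\to\Ext(C_{a-1}^s)$ lies in the image of $\partial_{a-1}$.
In particular
\begin{equation}\label{eq:zero}
\Ext^p(C_a^s)\to\Ext^p(C_{a-1}^s)\quad\text{is zero for $p<s$.}
\end{equation}

Let $\lambda_a=\partial_a(1)\in\Ext^s(C_a^s)$.
By the geometric boundary theorem, this is a permanent cycle in the Adams spectral sequence of $C_a^s\wedge Y$.
It represents $f_a^s$ smashed with the bottom cell of $Y$, and it maps to $\lambda_{a-1}$.

We claim that $\lambda_a$ is non-zero on the page $E_{a+1}$.
For $a=1$, the module $C_1$ is a shift of $E$, and $\lambda_1=\bar h_1^s\ne0$.
Suppose that the claim holds for $a-1$ and fails for $a$.
Then $\lambda_a$ is non-zero on $E_a$, so $\lambda_a=d_a(x)$ for some $x$ of filtration $s-a$.
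By \eqref{eq:zero}, $x$ maps to zero in the spectral sequence of $C_{a-1}^s\wedge Y$.
This forces $\lambda_{a-1}=0$ on $E_a$, a contradiction.

Thus $\lambda_s\ne0$ on $E_{s+1}$.
No later differential can reach filtration $s$, and so $f_s^s\ne0$.
\end{proof}

Fix $s$, put $N=2^{s+1}s$, and let $X=Sp(n)$ with $n\ge3s^2N=6s^32^s$.
Let $E'$ be the Postnikov section $\tau_{\le4N}E$, which is an $E_\infty$ algebra over $E$.
In $E'_*$ we have $\theta_i=0$ for $i>N$.
Every cell of $C_s$ has dimension greater than
\[
-\sum_{t=1}^s(2^{t+2}-2)>-2^{s+3}.
\]
So all cells of $C_s^s$ have dimension greater than $-4N$.
It follows that $f_s^s$ remains non-zero in $\pi_0(E'\wedge C_s^s)$.

For $0\le b<s^2$, consider the $N\times N$ matrix with entries
\[
x^{(b)}_{l,i}=x_{3Nb+2l+i}\qquad(0\le l<N,\ 1\le i\le N).
\]
All the subscripts are less than $n$.
Define the external determinant
\[
\bar u_b=\sum_\pi\operatorname{sgn}(\pi)\,x^{(b)}_{0,\pi(0)}\otimes\cdots\otimes x^{(b)}_{N-1,\pi(N-1)}\in\widetilde E'^{\,*}(X^{\wedge N}),
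\]
where $\pi$ runs over the bijections from the rows to the columns.
Let $u_b\in\widetilde E'^{\,*}(X)$ be its pull-back along the reduced diagonal.

\begin{Lem}\label{lem:weight}
For any $b_1,\dots,b_s$, the class $f_s\circ(u_{b_1}\cdots u_{b_s})$, with values in $E'\wedge C_s$, has weight at least $sN+1$.
\end{Lem}

\begin{proof}
By Proposition \ref{prop:ring}, the $l$-th row satisfies
\[
\sum_{i=1}^N\theta_ix^{(b)}_{l,i}=x_{3Nb/2+l}^2 .
\]
By Cramer's rule, each $\theta_i\bar u_b$ with $i\le N$ is therefore a signed sum of external products, each having a square as one of its factors.
Squares vanish on the suspension $\Sigma\Omega$.
Hence $(e^{\wedge N})^*\bar u_b$ is annihilated by each of $h_1,\dots,h_s$.
In particular, $(e^{\wedge N})^*\bar u_{b_t}$ lifts to $E'\wedge F_t$.

The product of these $s$ lifts is a lift of
\[
(e^{\wedge sN})^*(\bar u_{b_1}\otimes\cdots\otimes\bar u_{b_s})
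\]
to $E'\wedge D_s$.
So $f_s$ annihilates this class.
By the description of $\delta_{sN}$ in Section 2, the restriction of $u_{b_1}\cdots u_{b_s}$ to $B_{sN}$ is the pull-back of this class along $B_{sN}\to B_{sN}/B_{sN-1}$.
Thus $f_s\circ(u_{b_1}\cdots u_{b_s})$ is null on $B_{sN}$.
\end{proof}

\begin{Lem}\label{lem:top}
There is a product $u'$ of $n-s^2N$ of the classes $x_j$ such that $u'\prod_bu_b$ reduces to the non-zero top class of $H^*(X;\F_2)$.
\end{Lem}

\begin{proof}
The ring $H^*(X;\F_2)$ is exterior on the $x_j$.
In $u_b$, the increasing bijection $\pi$ contributes the square-free monomial $\prod_lx_{3Nb+3l+1}$.
No other $\pi$ gives the same monomial, since by the rearrangement inequality the increasing bijection is the only one maximising $\sum_l(2l+\pi(l))^2$.
Different values of $b$ use disjoint sets of subscripts.
So the product of these monomials occurs in $\prod_bu_b$ with coefficient $1$.
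Take $u'$ to be the complementary monomial.
It annihilates every other monomial of length $s^2N$.
\end{proof}

Let $d=\dim X$.
Since $E'^{\,d}(X)=H^d(X;\Z_{(2)})$, Lemma \ref{lem:top} shows that $u'\prod_bu_b$ is a unit multiple of the class given by the collapse $X\to S^d$.
This collapse is stably split, because $X$ is parallelisable.
By Proposition \ref{prop:koszul} and the choice of $N$, the class
\[
f_s^s\circ\Bigl(u'\prod_bu_b\Bigr):\Sigma^\infty X\to\Sigma^dE'\wedge C_s^s
\]
is therefore non-zero.
Divide the $s^2$ classes $u_b$ into $s$ groups of $s$, and apply Lemma \ref{lem:weight} to each group.
We find that this class has weight at least
\[
(n-s^2N)+s(sN+1)=n+s .
\]
Hence $\cat Sp(n)\ge n+s$.

Finally, given $n\ge2$, put $s=\lfloor\log_2n-3\log_2\log_2n-3\rfloor$.
If $s\ge1$, then $6s^32^s\le n$, and the bound just proved applies.
If $s\le0$, the ordinary cup-length gives $\cat Sp(n)\ge n\ge n+s$.
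This proves Theorem \ref{thm:general}.\qed

\end{document}
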